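# Non-vanishing of Dirichlet theta values: a proof of Louboutin's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Louboutin's conjecture that $\theta(1,\chi)\ne0$ for every nontrivial Dirichlet character modulo a prime $p$. In fact we find the exact $p$-adic valuation of the normalised value. We then extend the non-vanishing to all primitive characters of prime-power conductor.

## 1. Introduction

Let $\chi$ be a primitive Dirichlet character of conductor $N$, with $\chi(-1)=(-1)^\epsilon$ and $\epsilon\in\{0,1\}$. Put
$$\theta_\chi(\tau)=\sum_{n\in\mathbb Z}n^\epsilon\chi(n)e^{\pi i n^2\tau/N},\qquad \Theta(\chi)=\theta_\chi(i).$$
Up to a factor 2, $\Theta(\chi)$ is the number usually written $\theta(1,\chi)$. When it is nonzero, the root number of $L(s,\chi)$ equals $\Theta(\chi)/\overline{\Theta(\chi)}$ and can be computed from about $\sqrt N$ terms. Louboutin [L2] conjectured that $\Theta(\chi)\neq0$ whenever $N$ is prime; see also [BMT, §1.4].

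**Previous results.**

- Louboutin [L1] and Louboutin–Munsch [LM] proved non-vanishing for $\gg p/\log p$ characters modulo $p$.
- De la Bretèche, Munsch and Tenenbaum [BMT] improved this to $p/(\log p)^{0.086\ldots+o(1)}$.
- Harper [H] announced a positive proportion in 2026.
- Bengoechea [B] treated the non-quadratic characters modulo large primes $p$ for which $(p-1)/2$ is also prime.
- Cohen and Zagier [CZ] examined all conductors up to 52100. Up to conjugation they found exactly two characters with $\Theta(\chi)=0$, of conductors 300 and 600. So some condition on $N$ is necessary.

**Theorem 1.** *If $\chi$ is primitive and its conductor is a prime power, then $\Theta(\chi)\ne0$. In particular, Louboutin's conjecture is true.*

We do not decide whether 300 and 600 are the only exceptions among the remaining conductors.

For prime conductor we prove more. Let $\vartheta(\tau)=\sum_n e^{\pi in^2\tau}$. Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$, and let $v$ be the resulting valuation, with $v(p)=1$. Let $\omega$ be the Teichmüller character modulo $p$.

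**Theorem 2.** *Let $p$ be an odd prime and $\chi=\omega^{2k+\epsilon}$, where $0<2k+\epsilon<p-1$. Then*
$$v\left(\frac{\Theta(\chi)}{\vartheta(i)^{1+2\epsilon}}\right)=
\begin{cases}\dfrac{\epsilon-k}{p-1},&p\equiv1\pmod 4,\\[3mm]
\dfrac{p-1-2\epsilon}{2(p^2-1)}-\dfrac{k}{p-1},&p\equiv3\pmod 4.\end{cases}$$

**Method.** The starting point is the work of Bober, Ge and Milinovich [BGM]. They show that the mean value of the $Z$-function of $\chi$ is governed by a Gauss sum with quadratic phase. They decide when such sums vanish by taking square roots of $\chi$. Modulo $p$, with $\zeta=e^{2\pi i/p}$ and $g$ the Gauss sum, their identity is
$$\sum_{n\ne0}\chi(n)\zeta^{rn^2}=\sum_{\psi^2=\chi}\bar\psi(r)\,g(\psi)\qquad(p\nmid r).\tag{1}$$
They show algebraically that the two terms on the right cannot cancel. For prime powers they linearise $\chi$ near 1 and obtain a quadratic-residue criterion.

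For even $\chi$, the sums (1) are constant terms of $\theta_\chi$ at cusps. We carry their non-vanishing from the cusps to the interior point $i$. The two terms in (1) have valuations differing by $1/2$, so only one survives modulo $\sqrt p$. This gives a congruence between $\theta_\chi^p$ and a monomial in two Eisenstein series (Proposition 5). At $\tau=i$ these two series differ only by a unit.

For prime powers we combine the linearisation with Shimura reciprocity, which was applied to $\Theta(\chi)$ in [B], and with Galois averaging in the style of Rohrlich [R].

## 2. Preliminaries

In §§2–4, $p=2m+1$ is an odd prime. Let $\mathcal O$ be the valuation ring of $v$ and $\mathfrak m$ its maximal ideal. Put $q=e^{\pi i\tau}$ and $D=q\,d/dq$. The classical theta identities used below can be found in [BB, WW].

### 2.1. A $q$-expansion principle

Let $\Gamma$ be the theta group, generated by
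$$S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad U=\begin{pmatrix}1&2\\0&1\end{pmatrix}.$$
Let $\xi$ be the character of $\Gamma$ with $\xi(S)=i$ and $\xi(U)=1$; it is the inverse of the multiplier of $\vartheta^2$. With $\lambda$ the modular lambda function, put
$$t=1-2\lambda,\qquad h=(1-t^2)/64\in q+q^2\mathbb Z[[q]].$$
Then $t\circ\gamma=\xi(\gamma)^2t$ and $Dt=-32h\vartheta^4$. The function $h$ identifies $\Gamma\backslash\mathbb H$ with $\mathbb C^\times$. On the orbit $\Gamma i$ we have $t=0$ and $h=1/64$.

Let $\mathcal R$ be the ring of holomorphic functions on $\mathbb H$ that are invariant under a finite-index subgroup of $\Gamma$ and meromorphic at the cusps. We use two kinds of congruence:

- $F\equiv_\infty G\pmod\kappa$ means that all Fourier coefficients of $F-G$ at $\infty$ lie in $\kappa\mathcal O$.
- $F\equiv_\Gamma G\pmod \kappa$ means that $F\circ\gamma\equiv_\infty G\circ\gamma\pmod\kappa$ for every $\gamma\in\Gamma$.

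**Lemma 3.** *If $F\in\mathcal R$ and $F\equiv_\Gamma0\pmod\kappa$, then $F(\tau)\in\kappa\mathcal O$ for all $\tau\in\Gamma i$.*

*Proof.* We may take $\kappa=1$. The elementary symmetric functions of the finite set $\{F\circ\gamma\}$ are $\Gamma$-invariant, so they are Laurent polynomials in $h$. Their Fourier coefficients lie in $\mathcal O$, and hence so do their coefficients as Laurent polynomials. As $1/64$ is a unit, $F(\tau)$ is a root of a monic polynomial over $\mathcal O$. ∎

### 2.2. Theta quotients

For $f:\mathbb Z/N\to\mathbb C$ of parity $(-1)^\epsilon$, put
$$[f]=\vartheta^{-1-2\epsilon}\sum_n n^\epsilon f(n)q^{n^2/N}\in\mathcal R,\qquad \hat f(n)=N^{-1/2}\sum_{r\bmod N} f(r)e^{2\pi i rn/N}.$$
The definition and Poisson summation give
$$[f]\circ U=[e^{2\pi in^2/N}f],\qquad [f]\circ S=(-i)^\epsilon[\hat f].\tag2$$
Until §5 we take $N=p$.

### 2.3. Eisenstein series

Let $\vartheta(z,\tau)=\sum_l q^{l^2}e^{2\pi ilz}$. Its zeros are simple and lie at $z\in\frac{1+\tau}2+\mathbb Z+\tau\mathbb Z$. For $a,b\in\mathbb Z$ put
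$$E_{a,b}=\frac1{\vartheta^2}\cdot\frac{\sum_l(a+pl)\zeta^{bl}q^{l^2+2al/p}}{\sum_l\zeta^{bl}q^{l^2+2al/p}}
=\frac1{\vartheta^2}\left(a+\frac p{2\pi i}\frac{\partial_z\vartheta}{\vartheta}\Big(\frac{a\tau+b}p,\tau\Big)\right).\tag3$$
This lies in $\mathcal R$ and depends only on $(a,b)$ modulo $p$.

Clearly $E_{a,b}\circ U=E_{a,2a+b}$. Logarithmic differentiation of
$$\vartheta(z/\tau,-1/\tau)=(\tau/i)^{1/2}e^{\pi iz^2/\tau}\vartheta(z,\tau)$$
gives $E_{a,b}\circ S=iE_{b,-a}$. For $|a|<p/2$, the series in the denominator of (3) is a unit of $\mathcal O[[q^{1/p}]]$. Therefore
$$E_{a,b}\circ\gamma=\xi(\gamma)E_{(a,b)\gamma},\qquad E_{a,b}\equiv_\infty a\vartheta^{-2}\pmod p.\tag4$$

Put $X=E_{1,0}$ and $Y=E_{0,1}$. By (4), $E_{a,b}\equiv_\Gamma aX+bY\pmod p$. Since $Si=i$ and $Y\circ S=iX$, Lemma 3 gives
$$X(i)\in\mathcal O,\qquad Y(i)=iX(i),\qquad E_{a,b}(i)\equiv(a+bi)X(i)\pmod p.\tag5$$

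### 2.4. The Hasse invariant

Let $P_m$ be the Legendre polynomial, and put
$$A=P_m(t),\qquad B=-\tfrac14(1-t^2)P_m'(t),\qquad C=2hA^2+3B^2.$$
Then $A\circ\gamma=\xi(\gamma)^{2m}A$, $B\circ\gamma=\xi(\gamma)^{2m+2}B$ and $C\circ\gamma=C$. Modulo $p$ we have
$$\vartheta^{2-2p}\equiv_\infty A,\qquad D\vartheta\equiv_\infty B\vartheta^{2p+3},\qquad D^2\vartheta\equiv_\infty C\vartheta^{4p+5}.\tag6$$

The first congruence is classical. Jacobi's formula $\vartheta^2=\sum_n\binom{2n}n^2(\lambda/16)^n$ and Lucas's theorem give
$$\vartheta^{2-2p}\equiv_\infty\sum_{n\le m}\binom{-1/2}{n}^2\lambda^n\equiv_\infty\sum_{n\le m}\binom mn\binom{-m-1}n\lambda^n=P_m(1-2\lambda).$$
Applying $D$ gives the second. Legendre's equation gives $dB/dt=\frac14m(m+1)A$, so $DB\equiv_\infty2hA\vartheta^4$. Applying $D$ again gives the third.

Finally, $P_{2r}(0)=(-4)^{-r}\binom{2r}r$ and $P'_{2r+1}(0)=(2r+1)P_{2r}(0)$. So on $\Gamma i$,
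$$B\text{ is a unit if }p\equiv3\ (4);\qquad B=0\text{ and }A,C\text{ are units if }p\equiv1\ (4).\tag7$$

## 3. The congruence

Let $\varpi\in\mathbb Q_p(\zeta)$ satisfy $\varpi^{p-1}=-p$ and $\zeta\equiv1+\varpi\pmod{\varpi^2}$. Stickelberger's congruence [La, Ch. 1, Thm 2.1] gives
$$g(\omega^{-j})\in-\frac{\varpi^j}{j!}(1+p\mathbb Z_p)\qquad(1\le j\le p-2).\tag8$$
It is usually stated with relative error $\varpi$. But $g(\omega^{-j})/\varpi^j$ is fixed by $\operatorname{Gal}(\mathbb Q_p(\zeta)/\mathbb Q_p)$, so it lies in $\mathbb Q_p$, and (8) follows.

Fix $\epsilon$ and put $d=m-\epsilon$. We regard $\omega^j$, for $j\ge0$, as a function on $\mathbb F_p$, with $\omega^j(0)=0$ for $j>0$ and $\omega^0$ identically 1. For $0\le k\le d$ put
$$f_k=\varpi^k\omega^{2k+\epsilon},\qquad R_k=b_kx^{d-k}y^k,\qquad b_k=\frac{2^kd!}{(d-k)!}.$$
The $R_k$ form a basis of the $\mathcal O$-module $V$ of binary forms of degree $d$. Define a linear map $R\mapsto u_R$ on $V$ by $u_{R_k}=[f_k]$. Note that
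$$u_R\equiv_\infty0\pmod{\varpi^j}\quad\text{if }y^j\text{ divides }R.\tag9$$
Write $R\circ\gamma$ for the form obtained by applying $\gamma$ to the column vector $(x,y)$.

It is classical that the two halves of the Weil representation reduce modulo $p$ to symmetric powers. We need the following explicit version.

**Lemma 4.** *For $R\in V$ and $\gamma\in\Gamma$ there is $R'\in V$ with*
$$u_R\circ\gamma=u_{R'},\qquad R'\equiv\xi(\gamma)^{-d}\,R\circ\gamma\pmod{\sqrt p\,V}.$$

*Proof.* Since $U^p$ and $S^4$ act trivially on both sides, it suffices to treat $U$ and $S$. Let $\Lambda=\bigoplus_k\mathcal Of_k$.

*The matrix $U$.* For all $n\in\mathbb F_p$ we have $\zeta^n=\sum_{j=0}^{p-1}c_j\omega^j(n)$, where
$$c_0=1,\qquad c_j=\frac{g(\omega^{-j})}{p-1}\quad(0<j<p-1),\qquad c_{p-1}=\frac{-p}{p-1}.$$
By (8) and Wilson's theorem, $c_j\in\frac{\varpi^j}{j!}(1+p\mathbb Z_p)$ for every $j$. Now
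$$\zeta^{n^2}f_k=\sum_jc_j\varpi^k\omega^{2(k+j)+\epsilon}.$$
(The indices $j$ and $j+m$ correspond to the two square roots in (1).) If $k+j>d$, then $\omega^{2(k+j)+\epsilon}=\omega^{2l+\epsilon}$, where $0\le l\le d$ and $k+j-l$ is a positive multiple of $m$. Such a term lies in $\varpi^m\Lambda=\sqrt p\,\Lambda$. Hence
$$\zeta^{n^2}f_k\equiv\sum_{j\le d-k}\frac{f_{k+j}}{j!}\pmod{\sqrt p\,\Lambda}.$$
The binomial theorem gives $R_k(x+2y,y)=\sum_{j\le d-k}R_{k+j}/j!$, as required.

*The matrix $S$.* Put $l=d-k$. We claim that
$$\hat f_k\equiv-\frac{\varpi^m}{\sqrt p}\,\frac{f_l}{(2l+\epsilon)!}\pmod{\sqrt p\,\Lambda}.$$
If $0<2k+\epsilon<p-1$, this follows from (8), since the transform of a nontrivial character $\chi$ is $g(\chi)\bar\chi/\sqrt p$. The other two cases have $\epsilon=0$, and follow from
$$\hat f_0=\sqrt p\,f_0+\frac{\varpi^m}{\sqrt p}f_m,\qquad \hat f_m=(p-1)\frac{\varpi^m}{\sqrt p}f_0-\sqrt p\,f_m.$$

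Gauss's evaluation $g(\omega^{-m})=i^{m^2}\sqrt p$ and (8) give $-\varpi^m/\sqrt p\equiv i^{m^2}m!\pmod p$. Also, modulo $p$,
$$b_l=\prod_{j<l}(2d-2j)\equiv(-1)^l\frac{(2l+\epsilon)!}{2^l\,l!},\qquad
\frac{m!}{2^l\,l!}=2^{-m}(2m)^\epsilon b_k\equiv(-1)^\epsilon\Big(\frac2p\Big)b_k.$$
By (2), $u_{R_k}\circ S=u_{R'}$ with
$$R'\equiv i^{\epsilon+m^2}\Big(\frac2p\Big)(-1)^lb_kx^ky^l .$$
Since $(\frac2p)=i^{m(m+1)}$, this equals $i^{-d}R_k(-y,x)$. ∎

**Proposition 5.** *If $R\in V$ has coefficients in $\mathbb Z$, then*
$$u_R^{\,p}\equiv_\Gamma B^\epsilon\,R(X,Y)\pmod p.$$

*Proof.* Let $\gamma\in\Gamma$ have first column $(a,c)$, and write $\xi=\xi(\gamma)$. By Lemma 4 and (9),
$$u_R\circ\gamma\equiv_\infty\xi^{-d}R(a,c)\,[f_0]\pmod\varpi.$$
Since $n^\epsilon\omega^\epsilon(n)\equiv n^{2\epsilon}\pmod p$, (6) gives
$$[f_0]^p\equiv_\infty\vartheta^{-p(1+2\epsilon)}D^\epsilon\vartheta\equiv_\infty B^\epsilon\vartheta^{-2d}\pmod p.$$
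Taking $p$-th powers turns a congruence modulo $\varpi$ into one modulo $p$. So
$$u_R^{\,p}\circ\gamma\equiv_\infty\xi^{-dp}R(a,c)B^\epsilon\vartheta^{-2d}\pmod p.$$
On the other hand, (4) gives
$$\big(B^\epsilon R(X,Y)\big)\circ\gamma\equiv_\infty\xi^{d+2\epsilon(m+1)}R(a,c)B^\epsilon\vartheta^{-2d}\pmod p.$$
The two exponents of $\xi$ differ by $2m(m+1)$, which is divisible by 4. ∎

## 4. Proof of Theorem 2

**Lemma 6.** *We have $v(X(i))=p/(p^2-1)$ if $p\equiv3\pmod4$, and $v(X(i))=0$ if $p\equiv1\pmod 4$.*

*Proof.* Gauss's product $\vartheta=\prod_{n\geq1}\frac{1-(-q)^n}{1+(-q)^n}$ gives
$$\vartheta(p\tau)\prod_{a=0}^{p-1}\vartheta\Big(\frac{\tau+2a}p\Big)=\vartheta(\tau)^{p+1}.$$
Put $u(\tau)=\vartheta(\tau/p)/\vartheta(\tau)$, which is $u_{x^m}$ for $\epsilon=0$. As $\vartheta(i/p)=\sqrt p\,\vartheta(pi)$, we get
$$u(i)\prod_{a=0}^{p-1}u(i+2a)=\sqrt p.\tag{10}$$
Proposition 5, Lemma 3 and (5) give
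$$u(i+2a)^p\equiv(1+2ai)^mX(i)^m\pmod p.$$
Some factor in (10) has valuation at most $1/(2p+2)$. Hence $m\,v(X(i))<1/2$.

If $p\equiv3\pmod4$, every $1+2ai$ is a unit. So all $p+1$ factors in (10) have valuation $m\,v(X(i))/p$, which gives the result.

If $p\equiv1\pmod4$, then (4) and (6) give $X^p\equiv_\Gamma AX\pmod p$. Since $v(X(i))<1$, Lemma 3 gives $X(i)^{p-1}\equiv A(i)\pmod{\mathfrak m}$. By (7), $X(i)$ is a unit. ∎

### 4.1. Even characters, and all characters when $p\equiv3\pmod4$

Apply Proposition 5 to $R_k$ and evaluate at $i$. By Lemma 3 and (5),
$$\left(\varpi^k\frac{\Theta(\chi)}{\vartheta(i)^{1+2\epsilon}}\right)^p\equiv B(i)^\epsilon\,b_k\,i^k\,X(i)^d\pmod p.$$
In the present cases $B(i)^\epsilon$ is a unit, by (7). So the right side has valuation $d\,v(X(i))<1$, and the left side has the same valuation. With Lemma 6, this is the assertion of Theorem 2.

### 4.2. Odd characters when $p\equiv1\pmod4$

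Here $B(i)=0$, and we must go one order further. Note that $d=m-1$ is odd, $i\in\mathbb Z_p$, $\varpi^2$ divides $\sqrt p$, and $A$ is $\Gamma$-invariant.

Choose $n_0\in\mathbb Z$ with $2n_0\equiv i\pmod p$, and put
$$\gamma_0=SU^{n_0}=\begin{pmatrix}0&-1\\1&2n_0\end{pmatrix},\qquad \tau_0=\gamma_0i.$$
By (4) and (5), $Y(\tau_0)\equiv0\pmod p$. Let $\Gamma_0\subset\Gamma$ consist of the matrices whose lower left entry is divisible by $p$.

**Lemma 7.** *Let $F\in\mathcal R$, and suppose that the Fourier coefficients of each $F\circ\gamma$, $\gamma\in\Gamma$, have valuations bounded below. If $F\circ\gamma\equiv_\infty0\pmod\kappa$ for all $\gamma\in\Gamma_0$, then $F(\tau_0)\in\kappa\mathcal O$.*

*Proof.* Let $W=A-Y^{p-1}$. If $\gamma$ has lower left entry $c$, then (4) and (6) give $W\circ\gamma\equiv_\infty(1-c^{p-1})A\pmod p$. This is zero for $\gamma\notin\Gamma_0$. So $W^jF\equiv_\Gamma0\pmod\kappa$ for large $j$. Since $W(\tau_0)$ is a unit, Lemma 3 gives the result. ∎

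For $\gamma\in\Gamma_0$, the form $y\circ\gamma$ is a unit multiple of $y$ modulo $p$. So Lemma 4, (9) and Lemma 7 give
$$u_R(\tau_0)\in\varpi^2\mathcal O\quad\text{if }y^2\text{ divides }R.\tag{11}$$

Next let $w=u_{R_1}/\varpi=[\omega^3]$. For $\gamma\in\Gamma_0$, Lemma 4 and (9) give $w\circ\gamma\equiv_\infty c_\gamma w\pmod\varpi$ with $c_\gamma\in\mathbb Z_p^\times$. By (6),
$$w^p\equiv_\infty\vartheta^{-3p}D^2\vartheta\equiv_\infty C\vartheta^{p+5}\pmod p.$$
Hence Lemma 7 applies, with $\kappa=\varpi$, to $A^{(p+5)/2}w^{p(p-1)}-C^{p-1}$. By (7), $w(\tau_0)$ is a unit. That is,
$$v(u_{R_1}(\tau_0))=\frac1{p-1}.\tag{12}$$

Let $\mu=\min_{R\in V}v(u_R(i))$. By Lemma 4 and (12), $\mu\le1/(p-1)$. Choose $\kappa$ with $v(\kappa)=\mu$, and put
$$\varphi(R)=u_R(i)/\kappa\bmod\mathfrak m.$$
This is a nonzero linear form on $V/\mathfrak mV$. We determine it in the coordinates $L=x+iy$, $L'=x-iy$.

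- Since $y\circ\gamma_0\equiv L\pmod p$, (11) and Lemma 4 show that $\varphi$ kills all multiples of $L^2$.
- Since $Si=i$, Lemma 4 gives $\varphi(R)=\varphi(R(iy,-ix))$. This substitution sends $L'$ to $-L'$. As $d$ is odd, $\varphi(L'^d)=0$.

So $\varphi(R)$ is a fixed nonzero multiple of the coefficient of $LL'^{d-1}$ in $R$.

This coefficient is nonzero for $R_1\circ\gamma_0\equiv b_1(-y)^{d-1}L$. By (12), it follows that $\mu=1/(p-1)$. For
$$x^{d-k}y^k=2^{-d}i^k(L'+L)^{d-k}(L'-L)^k$$
the coefficient is $2^{-d}i^k(d-2k)$. This is a unit, because $d-2k$ is odd and $|d-2k|<p$. Thus $v(u_{R_k}(i))=1/(p-1)$ for every $k$. This completes the proof of Theorem 2. ∎

## 5. Proof of Theorem 1

By Theorem 2 we may take $N=p^\nu$ with $\nu\ge2$, where now $p=2$ is allowed. Suppose that $\Theta(\chi)=0$.

### 5.1. Galois conjugates

We use two theorems of Shimura.

**(a)** [S2, Prop. 2.2] If $\gamma\in SL_2(\mathbb Z)$ is diagonal modulo $2N$, with lower right entry $\delta$, then $[\chi]^4\circ\gamma=\chi(\delta)^4[\chi]^4$.

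**(b)** (Reciprocity at $i$; [S1, Thm 6.31], see also [B, §3].) Let $F$ be a modular function of level $M$ with Fourier coefficients in $\mathbb Q(\zeta_M)$, and suppose $F(i)=0$. Let $s=a^2+b^2$ be prime to $M$, and let $\gamma\in SL_2(\mathbb Z)$ satisfy
$$\begin{pmatrix}a&-b\\b&a\end{pmatrix}\equiv\begin{pmatrix}1&0\\0&s\end{pmatrix}\gamma\pmod M.$$
Then $F^{\sigma_s}(\gamma i)=0$, where $\sigma_s:\zeta_M\mapsto\zeta_M^s$ acts on the coefficients.

Take $F=[\chi]^4$ and $M=2N(p-1)$. With $b=0$ the matrix $\gamma$ is diagonal modulo $M$, so (a) and (b) give
$$\Theta(\chi^{a^2})=0\qquad\text{whenever }(a,M)=1.\tag{13}$$

### 5.2. Powers of 2

In each sum below we divide by the term $n=1$.

For $N\le16$, the other terms with $n>0$ have total absolute value at most $\sum_{n\ge3\text{ odd}}ne^{-\pi(n^2-1)/16}<0.7$. So $\Theta(\chi)\neq0$.

For $N=32$, $\chi(3)$ is a primitive eighth root of unity. The imaginary part of the term $n=3$ has absolute value $3^\epsilon e^{-\pi/4}/\sqrt2>0.32\cdot3^\epsilon$. The terms $n\ge5$ total less than $0.19\cdot3^\epsilon$. So $\Theta(\chi)\neq0$.

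For $N\ge64$, the character $\chi^8$ generates the group of even characters modulo $N/8$. Averaging (13) over $a$ gives
$$\sum_{n\equiv1\ (N/8)}n^\epsilon\chi(n)e^{-\pi n^2/N}=0.$$
The terms $n\ne1$ total at most $\sum_{l\ne0}|1+lN/8|\,e^{-\pi(l^2N/64+l/4)}$. This decreases when $N$ is doubled, and is less than $0.85$ at $N=64$. This is a contradiction.

### 5.3. Odd prime powers

Put $N'=N/p$. Write $\chi=\psi\rho$, where $\psi$ is a character modulo $p$ and $\rho$ has order $N'$. As in [BGM, §2.1], there is $\alpha\in\mathbb F_p^\times$ with
$$\chi(n+N'l)=\chi(n)\,\zeta^{\alpha l/n}\qquad(p\nmid n).\tag{14}$$
Call $y\in\mathbb F_p^\times$ *admissible* if $y/\alpha$ is a square. Taking $a\equiv1\pmod{2(p-1)}$ in (13), we get $\Theta(\psi\rho^s)=0$ whenever $s\alpha$ is admissible. The character $\psi\rho^s$ satisfies (14) with $s\alpha$ in place of $\alpha$.

**Step 1: a two-term relation.** Let $y=s\alpha$ be admissible, and put $\chi'=\psi\rho^s$. Let $j$ be a multiple of $p-1$ and put $b=2N'j$, so that $M\mid b^2$. With $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, we have
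$$\gamma:=T^{-b}\,ST^{-b}S^{-1}\equiv\begin{pmatrix}1&-b\\b&1\end{pmatrix}\pmod M.$$
So (b) gives $[\chi'](\gamma i)=0$.

By (2), $T^{-b}$ acts on $[f]$ by multiplying $f$ by $\zeta^{-jn^2}$, and $ST^{-b}S^{-1}$ does the same to $\hat f$. By (14), the restriction of $\chi'$ to the classes $\pm n\pmod p$ has Fourier transform supported on the classes $\pm y/n\pmod p$. Hence
$$\sum_{p\nmid n}n^\epsilon\chi'(n)\,\zeta^{-j(n^2+y^2/n^2)}e^{-\pi n^2/N}=0.$$
Here $j$ is arbitrary modulo $p$. By orthogonality, the part of $\Theta(\chi')$ with $n^2+y^2/n^2\equiv1+y^2$ vanishes. This condition says that $n\equiv\pm1$ or $\pm y\pmod p$.

Now average over the $s$ modulo $N'$ with $s\alpha\equiv y\pmod p$. This keeps exactly those $n$ with $\rho(n)^p=1$, that is, with $n^{p-1}\equiv1\pmod{N'}$. Let $r$ be the integer with
$$r\equiv y\pmod p,\qquad r^{p-1}\equiv1\pmod{N'},\qquad |r|<N'/2.$$
The remaining $n$ are those congruent to $\pm1$ or $\pm r$ modulo $N'$. Put
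$$H(a,b)=\sum_{l\in\mathbb Z}(a+N'l)^\epsilon\zeta^{bl}e^{-\pi(a+N'l)^2/N}.$$
Since $n$ and $-n$ contribute equally, we obtain, for every admissible $y$,
$$\begin{aligned}&H(1,y)=H(r,1)=0&&\text{if }y=\pm1,\\ &H(1,y)+\psi(y)\rho^s(r)H(r,1)=0&&\text{if }y\ne\pm1.\end{aligned}\tag{15}$$

**Step 2: $H(1,y)$ and $H(r,1)$ are not both zero.** If $\nu\ge3$, then $N'\ge p^2\ge9$, and
$$|e^{\pi/N}H(1,y)-1|\le2(N'+1)\sum_{l\ge1}l\,e^{-\frac{7\pi}9\sqrt{N'}\,l^2}<0.02.$$

Let $\nu=2$. For $\epsilon=0$ we have
$$H(a,b)=e^{-\pi a^2/p^2}\,\vartheta\Big(\frac{b+ia}p,i\Big)\ne0.\tag{16}$$
For $\epsilon=1$, (3) shows that $H(a,b)$ is a nonzero multiple of $E_{a,b}(i)$. By (5) and Lemma 6,
$$E_{1,y}(i)-iE_{y,1}(i)\equiv2X(i)\not\equiv0\pmod p.$$
This proves the claim in all cases.

**Step 3: reduction to even $\chi$.** By (15) and Step 2, neither $1$ nor $-1$ is admissible. So $p\equiv1\pmod4$, and the admissible $y$ are the non-residues. For these, $H(1,y)$ and $H(r,1)$ are both nonzero.

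Since $-1$ is a square, $\Theta(\bar\psi\rho^s)=\overline{\Theta(\psi\rho^{-s})}=0$. So (15) also holds with $\bar\psi$ in place of $\psi$, which forces $\psi(y)=\pm1$. Taking $y$ to be a primitive root gives $\psi^2=1$, so $\chi$ is even. Thus $\epsilon=0$, and
$$\big(H(1,y)/H(r,1)\big)^{2p}=1\quad\text{for every non-residue }y.\tag{17}$$

**Step 4: the case $\nu\ge3$.** By Poisson summation and the triple product, $H(a,0)$ is an even function of the real variable $a$, decreasing on $[0,N'/2]$. Since $|r|\ge2$, (17) gives $|H(1,y)|\le H(r,0)\le H(2,0)$. Separating the terms $l=0$, and using $N\ge125$ and $N'\ge N^{2/3}$, we get
$$\frac8N<e^{-\pi/N}-e^{-4\pi/N}\le4\sum_{l\ge1}e^{-\pi(N'l-2)^2/N}<5e^{-2.6N^{1/3}}.$$
This is false for $N\ge125$.

**Step 5: the case $\nu=2$.** Let $y\ge2$ be the least positive non-residue, and write $p=ky+j$ with $0<j<y$. Then $ky\equiv-j$ is a residue, so $k$ is a non-residue and $k\ge y$. Hence $y^2+1\le p$, and $r=y$.

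Put $\Phi(z)=e^{\pi z^2/2}\vartheta(z,i)/\vartheta(0,i)$. The transformation law gives $\Phi(iz)=\Phi(z)$, and clearly $\Phi(\bar z)=\overline{\Phi(z)}$. With $z=(y+i)/p$, (16) gives
$$\frac{H(1,y)}{H(y,1)}=\frac{\Phi(z)}{\Phi(i\bar z)}=\frac{\Phi(z)}{\overline{\Phi(z)}}.$$

As a function of $z^4$, $\Phi$ is entire of order $1/2$. Its zeros are $\frac{1+i}2\beta$, where $\beta$ runs over the Gaussian integers of odd norm. Take $\beta$ up to units and put $Z=4z^4$. Hadamard's theorem gives
$$\Phi(z)=\prod_\beta\Big(1+\frac Z{\beta^4}\Big),\qquad\log\Phi(z)=\sum_{k\ge1}\frac{(-1)^{k-1}}k s_kZ^k,\qquad s_k=\sum_\beta\beta^{-4k}.$$
The $s_k$ are real. Also $|s_k-1|<1/4$, because $\sum_\beta|\beta|^{-4}=\frac{\pi^2}8L(2,\chi_{-4})<\frac54$.

We have $|Z|\le4/p^2\le0.16$ and $\operatorname{Im}Z=16y(y^2-1)/p^4>0$. Using $|\operatorname{Im}Z^k|\le k|Z|^{k-1}\operatorname{Im}Z$, we find
$$\left|\frac{\operatorname{Im}\log\Phi(z)}{\operatorname{Im}Z}-1\right|<\frac14+\frac54\cdot\frac{0.16}{0.84}<\frac12.$$
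So $\Phi(z)/\overline{\Phi(z)}$ has argument strictly between $0$ and $12/p^2$. As $12/p^2<\pi/p$, it is not a $2p$-th root of unity. This contradicts (17), and Theorem 1 is proved. ∎

## References

[B] P. Bengoechea, *Galois action on special theta values*, J. Théor. Nombres Bordeaux 28 (2016), 347–360.

[BB] J. M. Borwein and P. B. Borwein, *Pi and the AGM*, Wiley, 1987.

[BGM] J. W. Bober, Z. Ge and M. B. Milinovich, *Biases in gaps between zeros of Dirichlet L-functions*, arXiv:2610.31744.

[BMT] R. de la Bretèche, M. Munsch and G. Tenenbaum, *Small Gál sums and applications*, arXiv:1906.12203.

[CZ] H. Cohen and D. Zagier, *Vanishing and non-vanishing theta values*, Ann. Math. Québec 37 (2013), 45–61.

[H] A. J. Harper, *Lower bounds for low moments of character sums, I: Short sums with general multiplicative weights*, arXiv:2607.01184.

[La] S. Lang, *Cyclotomic Fields I and II*, Springer, 1990.

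[L1] S. Louboutin, *Sur le calcul numérique des constantes des équations fonctionnelles des fonctions L associées aux caractères impairs*, C. R. Acad. Sci. Paris 329 (1999), 347–350.

[L2] S. Louboutin, *Efficient computation of root numbers and class numbers of parametrized families of real abelian number fields*, Math. Comp. 76 (2007), 455–473.

[LM] S. Louboutin and M. Munsch, *The second and fourth moments of theta functions at their central point*, J. Number Theory 133 (2013), 1186–1193.

[R] D. Rohrlich, *On L-functions of elliptic curves and cyclotomic towers*, Invent. Math. 75 (1984), 409–423.

[S1] G. Shimura, *Introduction to the Arithmetic Theory of Automorphic Functions*, Princeton, 1971.

[S2] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973), 440–481.

[WW] E. T. Whittaker and G. N. Watson, *A Course of Modern Analysis*, 4th ed., Cambridge, 1927, Chapters 21–22.
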